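# The Berge conjecture for torus-knot and cable classes, and integrality of finite surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a knot in $S^3$ with a lens space surgery and the Alexander polynomial of a torus knot is that torus knot, and we prove the corresponding statement for cables. This settles the Berge conjecture for the first two of Berge's families and completes the proof of the Goda–Teragaito conjecture. We also prove the conjecture of Boyer and Zhang that every finite surgery on a hyperbolic knot in $S^3$ is integral.

## 1. Introduction

The Berge conjecture says that every integral lens space surgery on a knot $K\subset S^3$ comes from Berge's doubly primitive construction. It is known in these cases:

- non-hyperbolic knots [Mo, BL, Wu];
- slopes $p\ge 4g(K)-1$ (Baker [B1]);
- knots of tunnel number one (Li–Moriah–Pinsky [LMP]);
- knots of genus at most five (Schmalian–Sivek [SS]; see also Guo [Gu]).

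In general, Greene [Gr] proved that some Berge knot has the same surgery, dual homology class and knot Floer homology as $K$. The remaining problem is to show that $K$ *is* that knot. This was open even for $19$-surgery on $T(4,5)$ [SS, §1].

The analogous statement fails in the Poincaré sphere. Baker [B2] found knots there that have lens space surgeries and are not doubly primitive, although their duals are homologous to duals of torus knots. We show that this cannot happen in $S^3$. Throughout, $a,b\ge2$ are coprime.

**Theorem A.** *Let $K_0=T(a,b)$ and $p=ab\pm1$, or let $K_0$ be the $(2,2ab\pm1)$-cable of $T(a,b)$ and $p=4ab\pm1$. If $S^3_p(K)$ is a lens space and $\Delta_K=\Delta_{K_0}$, then $K=K_0$.*

Thus the Berge conjecture holds whenever the Berge knot supplied by Greene's theorem is non-hyperbolic. We do not settle the case in which that knot is hyperbolic.

**Corollary B.**

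1. *A knot with a lens space surgery and the Alexander polynomial of a torus knot is that torus knot, up to mirror image.*
2. *(Goda–Teragaito conjecture.) If $p$-surgery on a hyperbolic knot of genus $g$ is a lens space and $p>0$, then $2g+8\le p\le4g-1$.*

Boyer and Zhang [BZ] proved that a finite surgery on a hyperbolic knot is integral or half-integral, and conjectured that it is integral. Li and Ni [LN] reduced this to ten possibilities for the slope, the surgered manifold and the knot Floer homology.

**Theorem C.** *If $K\subset S^3$ is hyperbolic, $r\in\mathbb Q$ and $\pi_1(S^3_r(K))$ is finite, then $r\in\mathbb Z$.*

The new tool is Theorem 2. From the surgery we build a symplectic 4-manifold that contains a sphere of square zero and has a cylindrical end carrying the pseudo-Anosov flow of $K$. When such spheres escape into the end, an index count forces them to break into at least three pieces. In the cases above, positivity of intersections allows too few pieces.

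The cobordisms of §3 are a toric version of constructions of Gay [Ga] and Etnyre–Min–Piccirillo–Roy [EMPR]. The use of square-zero spheres goes back to McDuff [McD]. Cornwell [Co] studied the contact structures supported by Berge duals.

## 2. Background and a model flow

In §§2–5, $K$ is a hyperbolic knot of genus $g$ with a positive L-space surgery. Write $E$ for its exterior, $\mu,\lambda$ for its meridian and longitude, $Y_r=S^3_r(K)$, and $K^*\subset Y_r$ for the dual knot. We use the following facts.

**(F1)** $K$ is fibered, has $g\geq 2$, and supports the standard contact structure. Its pseudo-Anosov monodromy has no fixed points (Ni [Ni], Ghiggini–Spano). The degeneracy slope equals the number $n$ of boundary prongs, and $2\le n\le4g-2$. If $Y_{p/q}$ has finite fundamental group, then $|p-qn|\le1$ (Gabai–Oertel). See [SS, §§2–3] for these statements and their sources.

**(F2)** If $r>2g-1$, the rational open book with binding $K^*$ supports a tight contact structure on both $Y_r$ and $-Y_r$. Indeed, $K^*$ is Floer simple [RR], and the contact invariant is the image of the generator in the bottom knot filtration [HP, Theorem 1.1].

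**(F3)** Let $W$ be a plumbing of spheres of square at most $-2$. Suppose its graph is linear, or is three-legged with central square at most $-3$. Then every tight contact structure on $\partial W$ arises by Legendrian surgery on the plumbing diagram [Ho, W]. The resulting Stein structure satisfies $|c_1(v)|\le -v^2-2$ for every vertex $v$. Tight structures on a lens space are distinguished by their $\mathrm{Spin}^c$ structures.

Let $\theta:E\to\mathbb R/\mathbb Z$ be the fibration. The *period* of a closed orbit of a flow transverse to the fibers is the absolute value of its degree under $\theta$. The following smoothing is of a standard type; compare [CC].

**Lemma 1.** *Fix an integer $s\ge1$ and a sign $\varepsilon$. There is a closed 2-form $\Omega$ on $E$, positive on the fibers, with the following properties. Let $X$ span $\ker\Omega$, with $d\theta(X)=1$, and orient $TE/X$ by $\Omega$. There is a line field $L\subset TE/X$, defined off finitely many "singular" orbits, such that:*

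- (a) *No closed orbit has period $1$.*
- (b) *Every closed orbit of period at most $s$ either covers a singular orbit, or is hyperbolic with stable line homotopic to $L$.*
- (c) *At a singular orbit $L$ has $\ell\ge3$ prongs. Relative to the prongs, the linearized flow of $\varepsilon X$ rotates by an arbitrarily small, irrational, negative angle.*
- (d) *Near $\partial E$ there are coordinates $(\theta,\varphi,f)$ with $\partial_\theta=\mu$, $\partial_\varphi=\lambda$ and $\Omega=df\wedge(d\varphi-d\theta/\nu)$. Here $\nu$ is irrational and arbitrarily close to $n$. Along $P\mu+j\lambda$, the line $L$ makes $nj-P$ half-turns relative to the direction tangent to the peripheral tori.*

*Proof.* Collapse the boundary of the fiber to a point and suspend the pseudo-Anosov map. Let $L$ be the stable line field.

Near an $\ell$-pronged orbit, including the collapsed one, use symplectic polar coordinates $(\rho,\sigma)$ on the fiber. The flow there is the Hamiltonian flow of $c_0\rho\sin\ell\sigma$, closed up by a rotation through a multiple of $2\pi/\ell$. Leaving $L$ unchanged, replace this Hamiltonian by
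$$\chi(\rho)\sin\ell\sigma+\eta\,\psi(\rho).$$
Here $0<\rho_1<\rho_2$ are small, and:

- $\chi=0$ on $[0,\rho_1]$, $\chi'>0$ beyond $\rho_1$, $\chi''>0$ just beyond $\rho_1$, and $\chi=c_0\rho$ for $\rho\ge\rho_2$;
- $\psi=\rho$ near $[0,\rho_1]$, and $\psi=0$ for $\rho\ge\rho_2$.

First take $\eta=0$. The new flow is $C^0$-close to the old one, and the local Hamiltonian flow has no periodic points with $\rho>\rho_1$. So each closed orbit of period at most $s$ is either an unchanged regular orbit or lies in a tube $\rho\le\rho_1$.

Now take $\eta\neq0$ small. Apart from the regular orbits, the orbits of period at most $s$ stay near these tubes. The Hamiltonian is $C^2$-small there, so these orbits are its critical points. The critical points are the center and $\ell$ saddles, located where $\chi'=|\eta|$ and $\sin\ell\sigma=-\operatorname{sign}\eta$. Along a saddle orbit, both $L$ and the stable line are constant in the polar frame. This gives (b), and with (F1) it gives (a). Choosing $\eta$ of the appropriate sign gives (c).

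Finally, delete a smaller tube about the collapsed orbit. The flow near its boundary is linear, of slope $\nu$ close to $n$. The number of relative half-turns of $L$ is $n$ along $\lambda$ and $0$ along $n\mu+\lambda$. This gives (d). ∎

## 3. Toric cobordisms

Extend the collar in (d) to $f\to\infty$, obtaining $\widehat E$. Since $H^2(E;\mathbb R)=0$, we have $\Omega=d\beta$. After adding a constant to $f$ and a closed form to $\beta$, we may assume $\beta=f(d\varphi-d\theta/\nu)$ on the collar. By Stokes' theorem, $f>0$ on $\partial E$. After choosing the constants below, we rescale $(\Omega,\beta,f)$ so that $\beta$ is as small as needed on $E$.

On $\mathbb R_h\times\widehat E$ take the symplectic form $\omega=d(h\,d\theta+\beta)$. Over the collar,
$$h\,d\theta+\beta=z\,d\theta+f\,d\varphi,\qquad z=h-f/\nu,$$
so $(z,f)$ is a moment map for the torus action.

Fix a sign $\varepsilon$, a constant $c>0$ and a slope $r=p/q>0$ with $q\le2$. Over the collar, restrict to the wedge
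$$z\ge0,\qquad \varepsilon(c-z-f/r)\ge0,$$
whose corner is $(0,rc)$. Take the region between the following two hypersurfaces. It contains the corner.

- $\Sigma=\{h=h_1\}$. Here $h_1$ is large if $\varepsilon=-1$, and $0<h_1<\min(c,rc/\nu)$ if $\varepsilon=+1$.
- $\Sigma'$ equals $\{h=h_2\}$ over $E$, where $\varepsilon(c-h_2)>0$ is small. It continues to the line $z+f/r=c$ along a short arc that is transverse to the rays from $(c,0)$ and along which $f$ increases. If $\varepsilon(\nu-r)>0$, we take $\Sigma'=\{h=h_2\}$.

Perform the symplectic cut along both sides of the wedge. This collapses $\mu$ along one side and $p\mu+q\lambda$ along the other. If $q=2$, the corner becomes an $A_1$ singularity, which we resolve by a small toric $(-2)$-sphere $w$. If $q=1$, put $w=0$. Call the result $Z_r^\varepsilon$. Smoothly it is the usual 2-handle cobordism for $r$-surgery.

**(Z1)** For the primitive $h\,d\theta+\beta$, the boundary $\Sigma$ is $S^3$ with the contact structure supported by $K$. It is concave if $\varepsilon=+1$ and convex if $\varepsilon=-1$. For the primitive $(h-c)d\theta+\beta$, the boundary $\Sigma'$ is concave. It is $-\varepsilon Y_r$, with the contact structure supported by $K^*$.

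**(Z2)** The two sides of the wedge give a symplectic disc $\Gamma$ bounded by $K$ and a symplectic disc $D$ bounded by $K^*$. If $q=1$ they meet once. If $q=2$ each meets $w$ once.

**(Z3)** Let $C=[\Gamma]$, capping off $S^3$ with a ball. Then $c_1(w)=0$, and for some $t\ge0$,
$$C\cdot(C+\tfrac w2)=\varepsilon r,\qquad C^2-c_1(C)+1=\varepsilon(2g-1),\qquad \mathrm{PD}[\omega]=c(C+\tfrac w2)-tw.$$
The second formula is adjunction, since $K$ has self-linking number $2g-1$. The third is read from the edge lengths.

**(Z4)** If $\varepsilon=+1$ and $\nu<5r/3$, we may take $h_1=3c/5$. Then every Reeb orbit on $\Sigma$ has action greater than $c$. Indeed, $K$ has action $\nu h_1$. Every other orbit has action approximately $h_1$ times its period, and its period is at least $2$.

## 4. The splitting theorem

A *configuration of sign $\varepsilon$* is a triple $(N,\Gamma,R)$ as follows.

- $N$ is a compact simply connected symplectic 4-manifold whose boundary is $S^3$ with the contact structure supported by $K$. The boundary is concave if $\varepsilon=+1$ and convex if $\varepsilon=-1$.
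- $\Gamma$ is an embedded disc bounded by $K$, cylindrical near $\partial N$.
- $R=\bigcup R_i$ is a finite union of closed embedded surfaces in the interior of $N$.
- $\Gamma$ and all the $R_i$ are holomorphic for one compatible almost complex structure.

Put $C=[\Gamma]\in H_2(N,\partial N)=H_2(N)$. Call a class $V$ *admissible* if $V\cdot R_i\ge0$ for all $i$ and $\varepsilon V\cdot C>0$.

**Theorem 2.** *Suppose $s=\varepsilon C^2$ is positive and $d=\varepsilon(s-n)$ satisfies $0<d<n$. Then one of the following holds.*

1. *$C$ is a sum of at least $d+2$ admissible classes.*
2. *$\varepsilon=+1$, and $C=V+V'$ with $V,V'$ admissible and $V'\cdot C\le d$.*

*Proof.* Assume that (2) fails.

**Setup.** Use Lemma 1 for this $s$ and $\varepsilon$. Glue $N$ to $Z_s^{-\varepsilon}$ along $S^3$, after rescaling and inserting a piece of symplectization. The two discs bounded by $K$ form a symplectic sphere $Q$ with $Q^2=0$.

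Attach a negative end $(-\infty,0]_t\times Y$, where $Y=\varepsilon Y_s$, to obtain a manifold $M$. Extend $D$ by $(-\infty,0]\times K^*$ to a proper plane. It meets $Q$ once.

The hypersurface $Y$ is a level set of $h$, so off $K^*$ its Reeb flow is a reparametrization of $\varepsilon X$. Perturb the contact form to be nondegenerate. Do this without changing its 2-jet along $K^*$, the singular orbits, or the orbits of period at most $s$, and without creating new orbits of period at most $s$.

Define the period of an oriented loop in $Y\setminus K^*$ to be $\int\varepsilon\,d\theta$. Reeb orbits off $K^*$ have positive period, and the positive meridian $\varepsilon(s\mu+\lambda)$ of $K^*$ has period $s$.

Choose a compatible $J$ that makes $Q$, $D$ and $R$ holomorphic, and is cylindrical and generic on the end. Somewhere injective curves in $\mathbb R\times Y$ are then regular [Dr]. We use SFT compactness [BEHWZ] and the winding bounds of [HWZ]: a nontrivial positive end winds at most $\lfloor CZ/2\rfloor$ times about its orbit, and a nontrivial negative end winds at least $\lceil CZ/2\rceil$ times.

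**Step 1: negative ends at $K^*$.** Consider a nontrivial negative end at the $m$-fold cover of $K^*$. A circle far out on this end has a peripheral class $\varepsilon(P\mu+j\lambda)$, with period $P$, and $m=\varepsilon(js-P)$. The Reeb direction is $\varepsilon(\nu\mu+\lambda)$, so the winding bound gives
$$P\ge \frac{m\nu}{|s-\nu|}>0.$$
If $\varepsilon=-1$, then $P=js+m$ and $P>m$, so $P>s$. If $\varepsilon=+1$, then $P=js-m$ with $j\ge1$, and the inequality becomes $P\ge j\nu$. Since $s<2\nu$, we conclude that
$$P>s,\qquad\text{or}\qquad \varepsilon=+1\ \text{ and }\ s-d\le P<s. \tag{1}$$
In particular, every nontrivial negative end, at any orbit, has positive period.

**Step 2: spheres that escape.** Let $\mathcal M$ be the space of embedded $J$-spheres homologous to $Q$. They are pairwise disjoint, and each meets $D$ exactly once.

Suppose that a sequence $S_i\in\mathcal M$ is contained in no compact set, and pass to an SFT limit. Its top level has punctures. No component of the top level covers $D$, since otherwise $S_i$ would meet $Q$.

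Fix a large $T$, and then take $i$ large. Call the components of $S_i\setminus\{t<-T\}$ the *pieces*. Each boundary circle of a piece has positive period, by Step 1. By Stokes' theorem, the sum of these periods is $s$ times the number of points of $S_i\cap D$ below level $-T$. Hence the sum is $s$, and the point $S_i\cap D$ tends to infinity.

A piece $\Pi$ misses $Q\cup D$, and $M\setminus(N\cup Q\cup D)$ is a product of $S^3\setminus K$ with an interval. So $\Pi$ can be pushed into $N\setminus\Gamma$, where it defines a class $[\Pi]\in H_2(N,\partial N)$. Positivity of intersections gives $[\Pi]\cdot R_i\ge0$. Pairing with closed classes in $N$ gives $\sum[\Pi]=C$.

Since $\Pi$ misses $\Gamma$, the number $[\Pi]\cdot C$ equals $\operatorname{lk}(\partial\Pi,K)$ up to a sign independent of $\Pi$. Summing over the pieces determines this sign, and shows that $\varepsilon[\Pi]\cdot C$ is the total period of the ends of $\Pi$. So every piece is admissible.

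Stokes' theorem also gives the following.

$(*)$ Let $\gamma\subset S_i$ be a circle below level $-T$ that misses $D$. It bounds a disc in $S_i$ that misses $D$. Orient $\gamma$ opposite to the boundary of this disc. Then its period is $\sum\varepsilon[\Pi]\cdot C$, summed over the pieces in the disc.

**Step 3: $\mathcal M$ meets a dense subset of $D$.** Let $U\subset D$ be the set of points lying on spheres in $\mathcal M$. It is nonempty, and it is open by automatic transversality [HLS].

By Step 2 and Gromov compactness, each frontier point of $U$ lies on a connected closed curve in the class $[Q]$ that is not in $\mathcal M$. Since $Q\cdot D=1$, adjunction shows that this curve has at least two distinct components. Each component has zero intersection with $Q$ and meets another component, so it has negative square.

There are only countably many irreducible curves of negative square, and each meets $D$ in a finite set. So the frontier of $U$ is countable. The complement of a countable set in a plane is connected, so $U$ is dense.

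**Step 4: a curve of index at least two.** Up to translation, $\mathbb R\times Y$ contains only countably many nontrivial somewhere injective curves of index at most $1$. Choose $x\in K^*$ so that none of them meets $\mathbb R\times\{x\}$. By Step 3, choose $S_i\in\mathcal M$ through points $(t_i,x_i)\in D$ with $t_i\to-\infty$ and $x_i\to x$. Pass to an SFT limit with this point marked.

No component of the limit has a nontrivial negative end at $K^*$. Indeed, by $(*)$ the period of such an end would equal $\varepsilon V\cdot C\le s$, where $V$ is a sum of pieces. Then (1) would give alternative (2).

It follows that no component has any end at $K^*$. Otherwise, going upward through covers of $\mathbb R\times K^*$, we would reach a nontrivial negative end there.

The marked point therefore gives a nontrivial genus-zero component $u$ in $\mathbb R\times Y$ that meets $\mathbb R\times\{x\}$. Since $S_i\cdot D=1$, it meets $\mathbb R\times K^*$ exactly once, transversely. So $u$ is somewhere injective, and by the choice of $x$,
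$$\operatorname{ind}(u)\ge2. \tag{2}$$

Apply $(*)$ to circles near the ends and nodes of $u$. A negative end would have nonpositive period, so there are none. The disc beyond a node contains no pieces. The disc beyond a positive end contains at least one piece. Thus, if $u$ has $k$ positive ends, then $C$ is a sum of $k$ admissible classes. Moreover, the asymptotic orbits $\gamma_1,\dots,\gamma_k$ have periods at most $s$.

**Step 5: the index bound.** Regard $L$ as a line field in the contact structure $\xi$, and hence as a section of $\xi^{\otimes2}$. Its index at an $\ell$-pronged singular orbit is $2-\ell<0$. By Lemma 1(d), its index at $K^*$ is $2+\varepsilon(n-s)=2-d$.

Choose trivializations $\tau$ of $\xi$ along the $\gamma_j$. Let $\mathrm{tw}_j$ be the number of half-turns of $L$ along the $j$-th end of $u$. The curve $u$ meets the cylinders over the singular orbits positively, and meets $\mathbb R\times K^*$ once. Hence
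$$2c_1^\tau(u^*\xi)+\sum_j\mathrm{tw}_j\le2-d. \tag{3}$$

We claim that $CZ_\tau(\gamma_j)\le\mathrm{tw}_j$. For hyperbolic orbits, equality holds by Lemma 1(b).

Suppose instead that $\gamma_j$ covers an $\ell$-pronged orbit. Let the prongs make $\Theta\in\frac1\ell\mathbb Z$ full turns along $\gamma_j$, and let $m_0$ be the largest integer strictly less than $\Theta$. By Lemma 1(c), $CZ_\tau(\gamma_j)=2m_0+1$, and the end winds $m\le m_0$ times about the orbit. Therefore
$$\mathrm{tw}_j=\ell\Theta-(\ell-2)m\ \ge\ 2m_0+\ell(\Theta-m_0)\ \ge\ 2m_0+1.$$
This proves the claim.

Combining the claim with (3),
$$\operatorname{ind}(u)=k-2+2c_1^\tau(u^*\xi)+\sum_jCZ_\tau(\gamma_j)\le k-d.$$
By (2), $k\ge d+2$. ∎

## 5. Configurations from surgeries

### 5.1. Exceptional spheres

**Lemma 3.** *Let $(N,\Gamma,R)$ be a configuration in which the $R_i$ are spheres of square at most $-2$ with negative definite intersection matrix. Suppose*
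$$\mathrm{PD}[\omega]=cP-\sum t_iR_i,\qquad c>0,\quad t_i\ge0,$$
*where $P$ is an integral class orthogonal to $R$. If $\varepsilon=+1$, assume also that $b^+(N)=1$, that $c_1(P)>0$, and that the boundary contact form has $K$ as an orbit and has no orbit of action at most $c$.*

*Let finitely many classes $e$ satisfy*
$$e^2=-1,\qquad c_1(e)=1,\qquad e\cdot P=1,\qquad e\cdot R_i\ge0.$$
*After adding an arbitrarily thin collar to $N$, they are all represented by embedded $J$-spheres, for one $J$ that makes $\Gamma\cup R$ holomorphic.*

*Proof.* We first show that any closed $J$-holomorphic representative of $e$ is an embedded sphere. A component $V\not\subset R$ has $0<\omega(V)\le c\,V\cdot P$. Hence $e=V+Z$, where $V$ is irreducible of multiplicity one and $Z\ge0$ is supported on $R$. Adjunction gives
$$0\le V^2-c_1(V)+2=-2e\cdot Z+Z^2+c_1(Z).$$
The right side is negative unless $Z=0$. So $V$ is an embedded sphere in the class $e$.

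If $\varepsilon=-1$, then $N$ is a blow-up of a ball [McD], so $e$ is an exceptional class. It has a representative for any $J$ that is convex at the boundary.

If $\varepsilon=+1$, fill $\partial N$ with a star-shaped ball. The resulting closed manifold has $b^+=1$ and $b_1=0$, and $(-c_1-e)\cdot[\omega]<0$. By wall-crossing and Taubes' theorem [LL, Ta], $e$ has a holomorphic representative for every compatible $J$. It is a sphere by the first paragraph.

Now stretch the neck in a thin collar of $\partial N$. If these spheres crossed arbitrarily long necks, SFT compactness would give a Reeb orbit of action at most $\omega(e)\le c$, up to a factor arbitrarily close to $1$. There is no such orbit. The spheres cannot lie in the exact region, so they eventually lie in the union of $N$ and the collar. ∎

We will blow down such a sphere only when it meets the other curves transversely at distinct points. A local isotopy then makes those curves normal fibers near the sphere. After blowing down they are complex lines in a ball, so the result is again a configuration.

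### 5.2. Four lattice models

Fix a sign $\varepsilon$. Choose $0<a'<a$ and $0<b'<b$ with $a'b+b'a=ab+\varepsilon$. Form a linear plumbing lattice
$$H_0:\qquad A\ \text{—}\ x\ \text{—}\ B .$$
Here $x^2=-1$. Read outward from $x$, the chains $A$ and $B$ have squares given by minus the Hirzebruch–Jung expansions of $a/a'$ and $b/b'$. Let $y_A,y_B$ be the neighbors of $x$, and let $v_A,v_B$ be the two end vertices.

The lattice $H_0$ is unimodular. Write $v^*$ for the dual basis. Inverting the tridiagonal matrix gives
$$x^*\!\cdot x^*=\varepsilon ab,\quad x^*\!\cdot v_A^*=\varepsilon b,\quad x^*\!\cdot v_B^*=\varepsilon a,\quad x^*\!\cdot y_A^*=\varepsilon a'b,\quad x^*\!\cdot y_B^*=\varepsilon b'a. \tag{4}$$

Define a characteristic covector $\kappa$ by $\kappa(v)=2+v^2$ on vertices. It is dual to $\sum v+v_A^*+v_B^*$, so $\kappa(x^*)=1+\varepsilon(a+b)$.

In each model below, $H$ is $H_0$ together with the indicated orthogonal classes $e,e',e_i$. Each of these has square $-1$ and $\kappa=1$. The notation $(m,k)$ means the $(m,k)$-cable of $T(a,b)$.

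| Model | $K_0$ | $r$ | $C$ |
|---|---|---|---|
| I | $T(a,b)$ | $ab-\varepsilon$ | $x^*-e$ |
| II | $(2,2ab-\varepsilon)$ | $4ab-\varepsilon$ | $2x^*-e$ |
| III | $(2,2ab+\varepsilon)$ | $4ab+\varepsilon$ | $2x^*+x-e_1-e_2$ |
| IV | $(m,mab-\varepsilon)$ | $m^2ab-\varepsilon(j+\frac12)$ | $mx^*-e_1-\dots-e_j-e$ |

Put $m=1$ in I and $m=2$ in II and III. Put $w=0$ in I–III and $w=e-e'$ in IV. We use IV only in the following cases:

- $\{a,b\}=\{2,3\}$ and $(m,j)=(2,1)$, $(2,2)$ or $(3,2)$;
- $\{a,b\}=\{2,5\}$ and $(m,j)=(2,1)$.

In every model, direct substitution gives
$$C\cdot(C+\tfrac w2)=\varepsilon r,\qquad C^2-\kappa(C)+1=\varepsilon(2g(K_0)-1),\qquad r>2g(K_0)-1. \tag{5}$$

The complement $\Lambda=\langle C,w\rangle^\perp$ is a plumbing lattice. In the first three models it is linear, with these vertex bases:

- I: $A,\ x-e,\ B$.
- II: $A,\ x-2e,\ B$.
- III: $A^-,\ x-e_2,\ e_1-x,\ -B^-$. Here $A^-$ is $A$ with $y_A$ replaced by $y_A-e_1$, and $B^-$ is $B$ with $y_B$ replaced by $y_B-e_2$.

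In IV it has the legs $A$ and $B$, together with the following center and third leg, where $\bar e=e+e'$.

| $(m,j)$ | center | third leg |
|---|---|---|
| $(2,1)$ | $x-e_1-\bar e$ | $\bar e-e_1$ |
| $(2,2)$ | $x-e_1-e_2$ | $e_2-\bar e,\ e_1-e_2$ |
| $(3,2)$ | $x-e_1-e_2-\bar e$ | $\bar e-e_2,\ e_2-e_1$ |

In every case (F3) applies, each vertex satisfies $|\kappa(v)|\le-v^2-2$, and the unweighted graph is an ADE diagram.

Let $R$ consist of the two chains $A$ and $B$, except in III, where it consists of the chains $(A^-,\,x-e_2)$ and $B^-$. The two chains are orthogonal, and $\kappa(v)=2+v^2$ on their vertices.

Let $W$ be the plumbing on $\Lambda$, and write $r=p/q$. Say that $K$ *realizes* the model if $g=g(K_0)$ and there is an oriented identification $\partial W=-\varepsilon Y_r$ for which the boundary map $\Lambda^*\to H_1(Y_r)$ is
$$v\longmapsto\pm\big(v\cdot(C+\tfrac w2)\big)\,\mu. \tag{6}$$
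Here $\Lambda^*$ is regarded as a quotient of $H$, and $\frac12$ is taken modulo $p$.

**Lemma 4.** *If $K$ realizes a model, there is a configuration of sign $\varepsilon$ with $H_2(N)=H$, $c_1=\kappa$ and $[\Gamma]=C$. Its closed curves are spheres representing the vertices of $R$, together with $w$ in model IV. It satisfies the hypotheses of Lemma 3 with $P=q(C+\frac w2)$.*

*Proof.* By (F2) and (F3), we can fill the boundary component $\Sigma'$ of $Z_r^\varepsilon$ with a Stein structure on $W$. Call the result $N$. Since $\pi_1(Y_r)$ is finite, (F1) gives $n\le r+1$, so (Z4) applies when $\varepsilon=+1$.

Both $H_2(N)$ and $H$ are obtained by gluing $\Lambda$ to $\langle C,w\rangle$ along their discriminant groups. By (6) the two gluings agree, after reversing all vertices of $\Lambda$ if necessary. So $H_2(N)=H$.

By (Z3) and (5), the characteristic covectors $c_1$ and $\kappa$ agree on $C$ and $w$. Their difference is therefore dual to $2z$ for some $z=\sum z_vv\in\Lambda$. Put $n_v=-v^2-2$. The bounds on $c_1(v)$ and $\kappa(v)$ give
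$$-z^2\le\sum n_v|z_v|.$$
On the other hand, $-z^2-\sum n_vz_v^2$ is the positive definite ADE form of the graph. Hence $z=0$ and $c_1=\kappa$.

The two chains of $R$ define disjoint Stein subdomains of $W$. Each has the same first Chern class as the minimal resolution of the corresponding cyclic quotient singularity. By (F3), it has the same contact boundary. Replace each subdomain by a small copy of that resolution.

This keeps the smooth manifold and $c_1$, and makes the vertices of $R$ symplectic spheres with orthogonal intersections. It changes $\mathrm{PD}[\omega]$ by a combination of the $R_i$ that pairs positively with each $R_i$. All coefficients of such a combination are negative, since the chains are negative definite. With (Z3) we obtain
$$\mathrm{PD}[\omega]=c(C+\tfrac w2)-tw-\sum t_iR_i,\qquad t,t_i\ge0. \tag{7}$$
When $\varepsilon=+1$, we have $b^+(H)=1$ and $\kappa(C)>0$ in every model. ∎

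**Proposition 5.** *The hyperbolic knot $K$ realizes neither I nor IV. If it realizes II, then $n=4ab$. If it realizes III, then $n\neq4ab$.*

*Proof.* In each case we contradict Theorem 2. We will always have $d\le3<n$, and we use $|p-qn|\le1$ throughout.

*Model I.* By Lemma 3, the classes $e$ and $x$ are represented by disjoint spheres. Each meets $\Gamma$ once, and $x$ also meets $y_A$ and $y_B$. Blow both down. The disc now has class $C'=x^*+x$, so $s=r+2\varepsilon$ and $1\le d\le3$.

The images of the $R_i$ form a basis of the homology, and $C'$ meets them twice in total. So the only decomposition of $C'$ into more than one admissible class is $y_A^*+y_B^*$. This excludes alternative (1).

By (4), alternative (2) would require $\varepsilon=+1$ and, say, $b'a\le3$. Then $b'=1$, $a\le3$ and $b\mid a-1$. So $K_0$ is the trefoil, contrary to $g\ge2$.

*Model II, with $n\ne4ab$.* Blow down $e$. Then $C'=2x^*$, $s=4ab$ and $d\in\{1,2\}$. Since $C'$ is orthogonal to $R$, so is every term of an admissible decomposition. Each term is therefore a positive multiple of $x^*$. There are at most two terms, and each term $V$ has $\varepsilon V\cdot C'\ge2ab>d$.

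*Model III, with $n=4ab$.* Here $s=r$ and $d=1$. Add to $R$ the spheres in the classes $e_1,e_2$ given by Lemma 3. The enlarged $R$ is a basis of $H$, and $C$ meets it twice in total. So an admissible decomposition has at most two terms, and if it has two then one is $y_A^*-e_1$. For $\varepsilon=+1$, the two terms pair with $C$ to give $2a'b-1$ and $2ab+2b'a$. Both exceed $1$.

*Model IV.* Apply Lemma 3 to $e'$. This sphere meets $w$ once and misses the other curves. Blow it down, and then blow down the image of $w$. By (7) and (Z4), Lemma 3 now applies with $P=C+e$. Use it to blow down $e_1,\dots,e_j$.

We obtain $C'=mx^*$ and $s=m^2ab$. Since $n=r\pm\frac12$, we have $d\in\{j,j+1\}$, and so $d+2>m$. As in model II, an admissible decomposition has at most $m$ terms, and each term $V$ has $\varepsilon V\cdot C'\ge mab>d$. ∎

## 6. Proofs of the main results

We use two standard facts.

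First, $S^3_r(K_0)=S^3_{r/m^2}(T(a,b))$ in every model. In this manifold, the two exceptional fibers of the exterior of $T(a,b)$ represent $mb\,\mu$ and $ma\,\mu$.

Second, let $\zeta\ne1$ be a $p$-th root of unity. The Reidemeister torsion of $S^3_{p/q}(K)$ at the character $\mu\mapsto\zeta$ has absolute value
$$\frac{|\Delta_K(\zeta)|}{|\zeta-1|\,|\zeta^{q'}-1|},\qquad qq'\equiv1\pmod p. \tag{8}$$
For a lens space whose Heegaard cores represent $k\mu$ and $k'\mu$, the value is $|(\zeta^k-1)(\zeta^{k'}-1)|^{-1}$. By Franz's lemma, these values determine $\{\pm k,\pm k'\}$. See [Tu].

### Proof of Theorem A

Suppose that $K$ is hyperbolic. It is fibered and $\Delta_K=\Delta_{K_0}$, so $g=g(K_0)$. By (8) and Franz's lemma, the cores of $Y_p$ represent $\pm ma\,\mu$ and $\pm mb\,\mu$.

Take any of the models I–III for $(K_0,p)$. Then $\partial W$ is a lens space, and its cores are the meridians of the end vertices. Let $\mu_0\in H_1(\partial W)$ be the image of a class $v$ with $v\cdot C=1$. By (4), the cores represent $\pm ma\,\mu_0$ and $\pm mb\,\mu_0$. Since $C^2=\varepsilon p$, the self-linking number of $\mu_0$ is $\varepsilon/p$. This is also the self-linking number of $\mu$ in $-\varepsilon Y_p$.

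An oriented lens space with a chosen core is determined by the self-linking number of that core. So there is an oriented identification $\partial W=-\varepsilon Y_p$ taking $\mu_0$ to $\pm\mu$. Thus $K$ realizes the model.

If $K_0$ is a torus knot, then $K$ realizes I. If $K_0$ is a cable, then $K$ realizes II for one sign $\varepsilon$ and III for the other. Both conclusions contradict Proposition 5.

So $K$ is not hyperbolic. By [Mo, BL, Wu], it is a positive torus knot or a cable of the kind in the statement. For these knots $\Delta(t)/(1-t)$ equals, respectively,
$$\frac{1-t^{ab}}{(1-t^a)(1-t^b)}\qquad\text{or}\qquad\frac{(1-t^{2ab})(1-t^{4ab\pm2})}{(1-t^{2a})(1-t^{2b})(1-t^{2ab\pm1})}.$$
Factorizations into powers of the polynomials $1-t^k$ are unique, so these knots have distinct Alexander polynomials. Hence $K=K_0$. ∎

### Proof of Corollary B

(1) Torus knots are distinguished up to mirror image by their Alexander polynomials. So by the cyclic surgery theorem [CGLS], and after mirroring, we may assume that the slope is a positive integer $p$.

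McCoy [McC, Theorem 1.2 and the discussion in §1] shows that all lens space slopes lie within $1$ of an integer determined by the Alexander polynomial. Since $T(a,b)$ has the lens space slopes $ab\pm1$, that integer is $ab$. The value $p=ab$ is excluded by (8), because $\Delta_{T(a,b)}$ vanishes at primitive $ab$-th roots of unity. Now apply Theorem A.

(2) The upper bound is due to Baker [B1]. Greene [Gr, Theorem 1.4] proved the lower bound with two possible exceptions, listed in [SS, §1]. They are $p=14$ with the knot Floer homology of $T(3,5)$, and $p=19$ with that of $T(4,5)$. The first was excluded in [SS]. Theorem A excludes both. ∎

### Proof of Theorem C

Suppose that $r\notin\mathbb Z$. By [BZ], and after mirroring, $r=p/2$ with $p>0$. By [LN, Theorem 1.2], there is a knot $K_0$ with the same knot Floer homology as $K$ and an orientation-preserving homeomorphism $Y_r\to S^3_r(K_0)$. The possibilities are $K_0=T(2,5)$ with $p=17$ or $23$, and the following cables.

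| $K_0$ | $p$ | $\varepsilon$ | $j$ |
|---|---|---|---|
| $(2,11)$-cable of $T(2,3)$ | $45,\ 43$ | $+1$ | $1,\ 2$ |
| $(2,13)$-cable of $T(2,3)$ | $51,\ 53$ | $-1$ | $1,\ 2$ |
| $(2,19)$-cable of $T(2,5)$ | $77$ | $+1$ | $1$ |
| $(2,21)$-cable of $T(2,5)$ | $83$ | $-1$ | $1$ |
| $(3,17)$-cable of $T(2,3)$ | $103$ | $+1$ | $2$ |
| $(3,19)$-cable of $T(2,3)$ | $113$ | $-1$ | $2$ |

The case $K_0=T(2,5)$ contradicts (F1), since then $n\le6$. The other eight cases are the instances of model IV, with $\varepsilon$ and $j$ as shown. By Proposition 5, it suffices to show that $K$ realizes the model.

The number $1/|ab-r/m^2|$ equals $8/3=[3,3]$, $8/5=[2,3,2]$ or $18/5=[4,3,2]$. By Moser's Seifert invariants [Mo], $-\varepsilon S^3_{r/m^2}(T(a,b))$ bounds the plumbing with legs $A$ and $B$, central weight one more than the first entry, and third leg given by the remaining entries. This plumbing is $W$.

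The meridians of $v_A$ and $v_B$ are the exceptional fibers, of classes $mb\,\mu$ and $ma\,\mu$. They generate $H_1$. So (4) shows that (6) holds for $K_0$.

The homeomorphism $Y_r\to S^3_r(K_0)$ sends $\mu$ to $u\mu$, where $u^2\equiv1\pmod p$ by the linking form. It remains to arrange $u=\pm1$. This is automatic when $p$ is prime, which leaves three values.

*The value $p=51$.* The only other possibility is $u=\pm16$. The plumbing has two legs consisting of a single $(-3)$-sphere. Under (6) their meridians have classes $-4$ and $13$, up to a common sign. Exchanging these legs is an orientation-preserving diffeomorphism that acts on $H_1$ by $-16$. Composing with it if necessary gives $u=\pm1$.

*The values $p=45$ and $p=77$.* The other possibilities are $u=\pm19$ and $u=\pm34$, respectively. Since $\Delta_K=\Delta_{K_0}$, the function (8) must be invariant under $\zeta\mapsto\zeta^u$. At primitive roots it equals
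$$\frac{|\zeta^{2ab}-1|}{|(\zeta^{2a}-1)(\zeta^{2b}-1)(\zeta^{2ab-1}-1)|}.$$
Take $\zeta=e^{2\pi i/p}$. For $p=45$, the values at $\zeta$ and $\zeta^{19}$ are approximately $2.39$ and $0.07$. For $p=77$, the values at $\zeta$ and $\zeta^{34}$ are approximately $4.04$ and $0.21$. Hence $u=\pm1$.

Thus $K$ realizes model IV, contradicting Proposition 5. ∎
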